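\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title{The hyperbolic rank of right angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hyperbolic rank of a nonabelian right angled Artin group is one less than the virtual cohomological dimension of the Coxeter group with the same nerve. The same holds for sufficiently thick right angled buildings. As an application, the Castelnuovo--Mumford regularity of the nerve over any field is monotone under quasiisometric embeddings of right angled Artin groups.
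\end{abstract}

\section{Introduction}

Let $L$ be a finite flag complex with vertex set $S$, and let $G_s$, $s\in S$, be finitely generated groups. The {\it graph product} $G_L$ is obtained from the free product of the $G_s$ by letting $G_s$ commute with $G_t$ whenever $s$ and $t$ are adjacent. For $G_s=\Z$ this is the right angled Artin group $A_L$, and for $G_s=\Z/2$ it is the right angled Coxeter group $W_L$.

We ask how large the dimension of a hyperbolic space inside such a group can be. The {\it hyperbolic rank} $\rank_h X$ of a metric space $X$ is the supremum of $\dim\partial Y$ over all proper geodesic Gromov hyperbolic spaces $Y$ which embed quasiisometrically into $X$. Groups always carry word metrics.

The notion goes back to Gromov \cite{G}. It was computed for symmetric spaces and for products of negatively pinched manifolds in \cite{BS1,FS}. Dranishnikov and Schroeder \cite{DS} discovered that a product of $n$ exponentially branching trees has hyperbolic rank $n-1$, although every factor has rank zero. Their question about trees of bounded valence was answered in \cite{BDS} for hyperbolic groups and by Rull for right angled groups (see the account in \cite{BBP3}). In particular a product of $n$ nonabelian free groups has hyperbolic rank $n-1$. Here we determine the rank of every right angled Artin group.

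\begin{Thm}\label{main}
If $L$ is not a simplex, then
$$\rank_h A_L=\vcd W_L-1 .$$
More generally there is a number $q=q(L)$ such that $\rank_h G_L=\vcd W_L-1$ whenever all $G_s$ are virtually nilpotent and have at least $q$ elements.
\end{Thm}

For finite $G_s$ the group $G_L$ is quasiisometric to a right angled building of type $W_L$. Some thickness is necessary: a right angled Coxeter group acting geometrically on $\Hy^2\times\Hy^2$ has $\vcd=4$ and hyperbolic rank $2$.

We prove both inequalities with coefficients. Throughout, $R$ is $\Z$ or a field. For a compactum $Z$ let $\dim_R Z$ be the supremum of all $n$ such that $\check H^n(Z,A;R)\neq0$ for some closed $A\subset Z$. The dimension of $W_L$ is read off from $L$ by the formula (see \cite[Section 8.5]{D})
\begin{equation}\label{vcd}
\vcd_R W_L=\max\{n\mid \widetilde H^{n-1}(L';R)\neq 0\text{ for a full subcomplex }L'\subset L\}.
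\end{equation}
For a field $R$ this number is the Castelnuovo--Mumford regularity of the Stanley--Reisner ring $R[L]$, compare \cite{CKV}.

\begin{Thm}\label{lower}
Suppose that $n=\vcd_R W_L\geq1$. Then there exist a hyperbolic group $\Gamma$ with $\dim_R\partial\Gamma\geq n-1$ and a number $q$, such that $\Gamma$ embeds quasiisometrically into every graph product $G_L$ whose vertex groups have at least $q$ elements.
\end{Thm}

The opposite inequality cannot come from the dimension of $A_L$, which may be arbitrarily large while $\vcd W_L=1$. It follows from a general result saying that nilpotent subgroups do not contribute to the hyperbolic rank.

\begin{Def}
A nilpotent resolution of length $n$ for a finitely generated group $G$ is an exact sequence of $RG$-modules
$$0\to B_n\to\cdots\to B_0\to R\to0$$
in which every $B_p$ is a finite (possibly empty) direct sum of modules $R[G/Q]$, where the subgroups $Q$ are finitely generated, virtually nilpotent and undistorted.
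\end{Def}

Such a resolution exists for example if $G$ acts cocompactly on an acyclic simplicial complex of dimension $n$ with stabilizers of this kind.

\begin{Thm}\label{upper}
Let $G$ have a nilpotent resolution of length $n\geq1$ over $R$. Then $\dim_R\partial Y\leq n-1$ for every proper geodesic hyperbolic space $Y$ which embeds quasiisometrically into $G$.
\end{Thm}

Quasiisometric embeddings between right angled Artin groups were studied recently by Bader, Bensaid and Petyt \cite{BBP1,BBP2,BBP3}. Most of their obstructions require the two groups to have the same dimension. The obstructions of Genevois \cite{Ge2} and of Hagen and Sisto \cite{HS} detect products of free groups. Combining Theorems \ref{lower} and \ref{upper} we obtain a homological obstruction without any assumption on the dimensions.

\begin{Cor}\label{monotone}
If $A_L$ embeds quasiisometrically into $A_{L'}\times\R^m$ for some $m$, then $\vcd_R W_L\leq\vcd_R W_{L'}$ for $R=\Z$ and for every field $R$.
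\end{Cor}

The group $A_L$ is coherent if and only if the $1$-skeleton of $L$ has no induced cycle of length at least four \cite{Dr}. Hence the lowest dimension gives a geometric description of coherence.

\begin{Cor}\label{plane}
The hyperbolic plane embeds quasiisometrically into $A_L$ if and only if $A_L$ is not coherent.
\end{Cor}

Only the obstruction is new in this statement. Our last application shows that torsion in the cohomology of $L$ is visible in the geometry. For a prime $p$ let $L_p$ be a flag triangulation of a disc attached to a circle by a map of degree $p$, and put $A(p)=A_{L_p}$.

\begin{Cor}\label{torsion}
The group $A(p)$ has hyperbolic rank $2$, but it contains no quasiisometrically embedded $\Hy^3$. For primes $p\neq p'$ there is no quasiisometric embedding $A(p)\to A(p')\times\R^m$, and
$$\rank_h(A(p)\times A(p))=5,\qquad \rank_h(A(p)\times A(p'))=4 .$$
\end{Cor}

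We leave open which $A_L$ contain $\Hy^n$ for $n\geq3$, and what the hyperbolic rank of a general right angled Coxeter group is.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Graph Products}

In this section we recall the normal form and use it to construct a short nilpotent resolution. Simplices of $L$ are regarded as subsets of $S$, and the empty set is a simplex. For a simplex $\sigma$ put $G_\sigma=\prod_{s\in\sigma}G_s$. This group is a retract of $G_L$, hence undistorted. We generate $G_L$ by a union of generating sets of the $G_s$.

\subsection{Normal Form and Syllables}

An {\it $s$-syllable} is a nontrivial element of $G_s$. A product of syllables is {\it reduced} if between any two $s$-syllables there is a $t$-syllable with $t$ neither equal nor adjacent to $s$. Every $g\in G_L$ is represented by a reduced word, and this word is unique up to exchanging consecutive syllables which belong to adjacent vertices \cite{Gr}.

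Thus the number of syllables of $g$ is well defined, and so is the $j$-th $s$-syllable $g(s,j)$. We put $g(s,j)=1$ if there are fewer than $j$ such syllables. Let $\sigma(g)$ be the set of all $s$ such that some reduced word for $g$ ends with an $s$-syllable. It is a simplex of $L$, and it is nonempty for $g\neq1$.

\begin{Lem}\label{normal}
\begin{description}
\item[(a)] The distance $d(g,g')$ is at least the number of pairs $(s,j)$ with $g(s,j)\neq g'(s,j)$.
\item[(b)] Let $\tau$ be a simplex. If $\tau$ meets $\sigma(g)$, then $gG_\tau$ contains an element with fewer syllables than $g$. Otherwise all other elements of $gG_\tau$ have more syllables than $g$.
\end{description}
\end{Lem}

\begin{proof}
Multiply $g$ on the right by an $s$-syllable. If $s\notin\sigma(g)$, the word stays reduced. If $s\in\sigma(g)$, the final syllable of a suitable reduced word is changed or removed. In both cases only one entry $g(s,j)$ changes, which gives (a). Removing the final syllable gives the first part of (b). If $\tau$ misses $\sigma(g)$, then a reduced word for $g$ followed by one for an element of $G_\tau$ is reduced.
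\end{proof}

\subsection{Nerve and Resolution}

The following is an algebraic version of Bestvina's construction \cite{B} for Coxeter groups. Chain complexes are augmented over $R$, and acyclic means that the reduced homology vanishes. We use the nerve lemma in this form: if a free complex is a finite sum of subcomplexes spanned by parts of a basis, and these subcomplexes and all their nonzero intersections are acyclic, then it has the homology of the nerve.

\begin{Pro}\label{resolution}
Let $n\geq\max\{1,\vcd_R W_L\}$ and let all $G_s$ be virtually nilpotent. Then $G_L$ has a nilpotent resolution of length $n$ over $R$.
\end{Pro}

\begin{proof}
We first construct finite graded sets $E_\sigma$, $\sigma\in L$, in degrees $0,\ldots,n$, and a differential on the free module $F$ with basis $\bigsqcup_\sigma E_\sigma$, such that the span $F_\sigma$ of $\bigsqcup_{\tau\supset\sigma}E_\tau$ is an acyclic subcomplex for every $\sigma$.

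Assume that this is done for all simplices properly containing $\sigma$. The sum $F'$ of the complexes $F_{\sigma\cup\{s\}}$, where $s$ runs over the vertices of $\lk\sigma$, has the homology of $\lk\sigma$ by the nerve lemma. Since $L$ is flag, $\lk\sigma$ is a full subcomplex. By (\ref{vcd}) and the universal coefficient theorem, $H_n(F')=0$ and $\widetilde H_{n-1}(F')$ is free. Add finitely many generators of degree at most $n-1$ to kill the reduced homology in degrees $-1,\ldots,n-2$. Then $H_n$ is still zero. The new group $\widetilde H_{n-1}$ contains the old one, with quotient a submodule of a free module, so it is free. We kill a basis of it by generators of degree $n$. The result is acyclic, and $E_\sigma$ is the set of added generators.

Now let $B$ be the free module with basis $(gG_\sigma,e)$, where $gG_\sigma\in G_L/G_\sigma$ and $e\in E_\sigma$. If $\partial e=\sum c_ie_i$ with $e_i\in E_{\sigma_i}$, then $\sigma_i\supset\sigma$, and we put $\partial(gG_\sigma,e)=\sum c_i(gG_{\sigma_i},e_i)$. It remains to show that $B$ is acyclic.

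For fixed $g$ the elements $(gG_\sigma,e)$ span a copy $gF$ of the acyclic complex $F=F_\emptyset$, and $B$ is the sum of these copies. Well order $G_L$ so that the number of syllables is nondecreasing. By Lemma \ref{normal}~(b), for $g\neq1$ the intersection of $gF$ with the sum of all earlier copies is isomorphic to $\sum_{s\in\sigma(g)}F_{\{s\}}$. This complex is acyclic by the nerve lemma. The claim follows by transfinite induction from the Mayer--Vietoris sequence.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Maps into Graph Products}

In this section we prove Theorem \ref{lower}. The graph product over a full subcomplex is a retract of $G_L$. So by (\ref{vcd}) we can assume that $\widetilde H^{n-1}(L;R)\neq0$. In particular $L$ is not a simplex. Put $d_L=\dim L+1$.

\subsection{A Hyperbolic Cube Complex}

We use the following result of Januszkiewicz and \'Swi\c{a}tkowski \cite{JS1}, see also \cite[Section 19]{JS2}. For every $m\geq2$ there is a finite orientable pseudomanifold of dimension $m-1$ which is flag, has no induced $4$-cycle, and whose vertices can be coloured with $m$ colours so that adjacent vertices have different colours. (It is constructed as a development of a simplex of groups, and the projection to the simplex is the colouring.)

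Fix such a complex $\Sigma$ with colour set $S$. Every simplex of codimension one lies in exactly two top simplices. Comparing the orientation with the order of the colours, we give each top simplex a sign, and two top simplices with a common face of codimension one have opposite signs.

The {\it type} of a simplex $\tau$ of $\Sigma$ is the set of colours which do not occur in $\tau$. Let $X_0$ be the finite cube complex whose vertices are the simplices of $\Sigma$ with type in $L$, and whose cubes are the intervals $\{\tau\mid\tau_1\subset\tau\subset\tau_2\}$ between two such simplices. An edge adds some $s\in S$ to the type or removes it. We call $s$ the {\it label} of the edge and say that we move {\it up} or {\it down} accordingly. Opposite edges of a square have the same label and direction, and the two labels of a square are adjacent in $L$.

The link of a vertex $\tau$ of type $\sigma$ is the join of $\lk_\Sigma\tau$, formed by the downward edges, and $\lk_L\sigma$, formed by the upward edges. It is flag. Hence the universal cover $X$ of a component of $X_0$ is a CAT(0) cube complex of dimension at most $d_L$. Let $\Gamma$ be its deck group. On the vertices of $X$ we use the edge metric.

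For a CAT(0) cube complex the following are equivalent \cite[Theorem 3.1]{Ge1}: it is hyperbolic; the shorter side of an isometrically embedded rectangular grid has bounded length; there is a number $\kappa$ such that no $\kappa$ hyperplanes all cross $\kappa$ other hyperplanes.

\begin{Lem}\label{hyp}
The complex $X$ is hyperbolic.
\end{Lem}

\begin{proof}
Assume that there is an isometrically embedded grid whose sides, from $a$ to $b$ and from $a$ to $b'$, are both longer than $2d_L$. The interval between $a$ and the opposite corner is the product of the intervals $I(a,b)$ and $I(a,b')$.

Choose a geodesic from $a$ to $b$ for which the sum of the cardinalities of the types is minimal. These cardinalities lie between $0$ and $d_L$, so the geodesic has an interior vertex $v$ from which both of its edges go down. These edges do not span a square, since otherwise we could replace $v$ by the opposite corner and decrease the sum. In the same way we find $v'\in I(a,b')$. At the vertex $(v,v')$ of the product, the parallel copies of these four edges go down and form an induced $4$-cycle in the link. But the downward part of a link is a full subcomplex of $\Sigma$, a contradiction.
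\end{proof}

\begin{Lem}\label{dimension}
$\dim_R\partial\Gamma\geq n-1$.
\end{Lem}

\begin{proof}
We use the alternating sum familiar from Coxeter groups \cite{D}. Let $K$ be the cube complex whose vertices are the simplices of $L$ and whose cubes are the intervals $[\sigma,\sigma']$. Let $\partial K$ consist of the cubes with $\sigma\neq\emptyset$. Then $K$ is the cone over $\partial K\cong L$, so $H^n(K,\partial K;R)\neq0$.

A vertex $v\in X$ of empty type lies over a top simplex of $\Sigma$ and thus has a sign $\epsilon(v)$. The union of the cubes containing $v$ is the image of a type preserving embedding $j_v:K\to X$. For a finitely supported cochain $\alpha$ on $X$ put
$$T\alpha=\sum_v\epsilon(v)\,j_v^*\alpha .$$
This defines a cochain map. For $s\in S$ let $v^s$ be obtained from $v$ by moving up along the edge with label $s$ and down along the other edge with label $s$. Then $v\mapsto v^s$ is an involution which reverses signs, and $j_v=j_{v^s}$ on every cube $[\sigma,\sigma']$ with $s\in\sigma$. Hence $T\alpha$ vanishes on $\partial K$.

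Fix one vertex $v_0$ of empty type. Extension by zero from the open star $j_{v_0}(K\setminus\partial K)$ is a cochain map $C^*(K,\partial K;R)\to C^*_c(X;R)$, and its composition with $T$ is multiplication by $\epsilon(v_0)$. Therefore $H^n(\Gamma;R\Gamma)=H^n_c(X;R)\neq0$. By \cite{BM} this module is the reduced \v Cech cohomology of $\partial\Gamma$ in degree $n-1$.
\end{proof}

\subsection{Weights on Hyperplanes}

As in \cite{DS}, we define a map by recording a finite amount of information about each hyperplane between a base vertex $o$ and a given vertex.

Consider a geodesic from $o$ to $x$. Two of its edges with label $s$ belong to the same {\it $s$-block} if all labels between them are equal or adjacent to $s$. Let $\beta_x(s,j)$ be the set of hyperplanes dual to the edges of the $j$-th $s$-block. It is empty if there is no such block. It does not depend on the geodesic, because any two geodesics differ by moves across squares.

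\begin{Lem}\label{blocks}
Every block has at most two edges.
\end{Lem}

\begin{proof}
The edges with label $s$ on a path go up and down alternately. So a block with three edges contains a downward edge, followed by a subpath with labels adjacent to $s$, followed by an upward edge. The types of the vertices of this subpath consist of neighbours of $s$. Since $L$ is flag, each of these vertices has an upward edge with label $s$. This edge is unique, and consecutive ones are opposite sides of a square. Hence the geodesic crosses the same hyperplane twice, which is impossible.
\end{proof}

Let $\omega$ assign a weight in $\{1,\ldots,k\}$ to each hyperplane, and write $\omega(\beta)$ for the sum of the weights in a set $\beta$. Assume that $|G_s|\geq2k+1$ and choose injections $\iota_s:\{0,\ldots,2k\}\to G_s$ with $\iota_s(0)=1$.

Read along a geodesic from $o$ to $x$ and write $s^{\omega(H)}$ on crossing a hyperplane $H$ with label $s$. This gives an element of $A_L$ which depends only on $x$. All exponents are positive, so its reduced word has one syllable $s^a$ for each $s$-block, and $1\leq a\leq2k$. Replace each $s^a$ by $\iota_s(a)$. We obtain a reduced word for an element $f_\omega(x)\in G_L$ with
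\begin{equation}\label{entries}
f_\omega(x)(s,j)=\iota_s\bigl(\omega(\beta_x(s,j))\bigr).
\end{equation}
For neighbours $x,x'$ the element $f_\omega(x)^{-1}f_\omega(x')$ has the form $\iota_s(a)^{-1}\iota_s(a')$. Thus $f_\omega$ is Lipschitz.

To get a lower bound we choose $\omega$ at random. Hyperplanes are unbounded, so one weight influences infinitely many pairs of points at a given distance. The next lemma allows us to ignore almost all of these pairs. Let $\cH(x)$ be the set of hyperplanes separating $o$ from $x$. For a hyperplane $H$ let $b(H)$ be the vertex nearest to $o$ in the halfspace not containing $o$. Then $\cH(b(H))$ consists of $H$ and the hyperplanes separating $o$ from $H$.

\begin{Lem}\label{local}
There is a constant $C$ with the following property. If $m$ lies on a geodesic from $o$ to $x$, then all but at most $C$ hyperplanes $H\in\cH(x)\setminus\cH(m)$ satisfy $d(b(H),x)\leq d(m,x)+C$.
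\end{Lem}

\begin{proof}
Let $\kappa$ be as in the criterion for hyperbolicity and put $C=d_L\kappa$. Let $H\in\cH(x)\setminus\cH(m)$. A member of $\cH(m)$ either crosses $H$ or separates $o$ from $H$. Since $d(b(H),x)=|\cH(x)\setminus\cH(b(H))|$, the inequality holds if $H$ crosses at most $C$ members of $\cH(m)$.

By Dilworth's theorem $\cH(m)$ is a union of $d_L$ nested chains. If $H$ crosses a member of one of these chains, then it crosses all later members. So if $H$ crosses more than $C$ members of $\cH(m)$, it crosses the last $\kappa$ members of some chain. For each chain fewer than $\kappa$ hyperplanes do this.
\end{proof}

We recall the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}. Consider finitely many events $E$, each depending on a specified set of independent random variables, and numbers $0\leq x_E<1$. If the probability of each $E$ is at most $x_E\prod(1-x_{E'})$, where $E'$ runs over the other events sharing a variable with $E$, then with positive probability no event occurs. Our use of it resembles the one for nonrepetitive colourings in \cite{AGHR}.

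\begin{proof}[Proof (of Theorem \ref{lower})]
By Lemmas \ref{hyp} and \ref{dimension} it suffices to find $k$ and $\omega$, independent of the groups $G_s$, such that $f_\omega$ is a quasiisometric embedding. Then $q=2k+1$ works. Choose the weights independently and uniformly.

Let $x,y$ be vertices and let $m$ be the median of $o,x,y$. Assume that
$$l:=d(m,x)\geq d(m,y)\qquad\text{and}\qquad l\geq l_0:=3|S|+12C .$$
The sets $\cH(x)\setminus\cH(m)$ and $\cH(y)\setminus\cH(m)$ are disjoint. Together they contain at most $2C$ hyperplanes which are exceptions in Lemma \ref{local}. Every other member $H$ of these sets satisfies $d(b(H),x)\leq3l+C\leq4l$.

Let $I$ be the set of pairs $(s,j)$ such that $\beta_m(s,j)$ is empty, $\beta_x(s,j)$ is nonempty, and neither $\beta_x(s,j)$ nor $\beta_y(s,j)$ contains an exception. For $(s,j)\in I$ both blocks are disjoint from $\cH(m)$. At most $|S|$ members of $\cH(x)\setminus\cH(m)$ lie in blocks which meet $\cH(m)$. So by Lemma \ref{blocks}
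$$l\geq|I|\geq\frac{l-|S|}{2}-2C\geq\frac l3 .$$
Let $E(x,y)$ be the event that $\omega(\beta_x(s,j))=\omega(\beta_y(s,j))$ for at least half of the pairs $(s,j)\in I$. If the weights on $\cH(y)$ are fixed, these equalities are independent and each has probability at most $1/k$. Hence $E(x,y)$ has probability at most $2^lk^{-l/6}$. It depends on at most $2l$ weights.

Choose $\Delta$ such that balls of radius $t\geq1$ in $X$ have at most $\Delta^t$ vertices. If $E(x,y)$ depends on the weight of $H$, then $d(b(H),x)\leq4l$ and $d(x,y)\leq2l$. So for given $H$ and $l$ there are at most $\Delta^{6l}$ such events. Put $x_E=(4\Delta^6)^{-l}$. The sum of the $x_E$ over all events depending on a given weight is at most $1/3$, so the corresponding product of the numbers $1-x_E$ is at least $2/3$. The local lemma therefore applies to every finite family of our events provided that
$$2^lk^{-l/6}\leq(4\Delta^6)^{-l}(2/3)^{2l}.$$
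This holds for $k\geq(18\Delta^6)^6$. By compactness there is an $\omega$ for which no event $E(x,y)$ occurs. Now (\ref{entries}) and Lemma \ref{normal}~(a) give
$$d(f_\omega(x),f_\omega(y))\geq l/6\geq d(x,y)/12 .$$
After exchanging $x$ and $y$ if necessary, this covers all pairs with $d(x,y)\geq2l_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Dimension of Hyperbolic Subspaces}

In this section we prove Theorem \ref{upper}. The preimages in $Y$ of the nilpotent cosets look like forests. This by itself only bounds the dimension of $Y$ by $n+1$. To gain one more dimension we use that these forests branch rarely. Along a long unbranched segment, an $(n+1)$-chain in $Y$ determines a cycle in $B_n$, and such a cycle is zero.

Let $Y$ be a proper geodesic hyperbolic space. We write $(x|y)_p$ for the Gromov product and choose $\delta\geq1$ such that always
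$$(x|y)_p\geq\min\{(x|z)_p,(z|y)_p\}-\delta,\qquad (x|y)_p\leq d(p,[x,y])\leq(x|y)_p+\delta .$$
The first inequality implies, for a suitable $\varepsilon>0$ and all finite sequences $x_0,\ldots,x_m$ in $Y$, that
\begin{equation}\label{visual}
\exp(-\varepsilon(x_0|x_m)_p)\leq2\sum_{i=1}^m\exp(-\varepsilon(x_{i-1}|x_i)_p),
\end{equation}
see the proof of \cite[III.H.3.21]{BH}.

Balls $B(p,t)$ are closed. An {\it $r$-path} is a finite sequence with steps of length at most $r$. The Rips complex $P_r(Q)$ of a metric space $Q$ has as simplices the finite subsets of diameter at most $r$. Chains are finite oriented simplicial chains with coefficients in an $R$-module $M$, and the support of a chain is the set of its vertices. No constant below depends on $M$.

\subsection{Doubling Subsets}

\begin{Def}
A subset $Q\subset Y$ is $N$-doubling if for all $p\in Y$ and $t\geq N$ the set $Q\cap B(p,20t)$ can be covered by $N$ sets of diameter at most $t$.
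\end{Def}

Buyalo and Schroeder \cite{BS2} used such sets to remove Euclidean factors from embedding problems. Their covers have one doubling constant for all finite unions of members. The flats of a right angled Artin group do not have this property, so we need a different argument.

\begin{Lem}\label{convex}
For all $N,r$ there is $D$ such that, if $x$ and $y$ are joined by an $r$-path in an $N$-doubling set, then $[x,y]$ lies in the $D$-neighbourhood of this path.
\end{Lem}

\begin{proof}
Let $t\geq\max\{N,r\}$ and assume that $p\in[x,y]$ has distance at least $10t$ from the path. For $j\geq0$ partition the points $z$ of the path with $10\cdot2^jt\leq d(p,z)<20\cdot2^jt$ into at most $N$ sets of diameter at most $2^jt$. Start at $x$, jump to the last point of the path in the same set, make one step along the path, and repeat. We reach $y$ and use each set at most once. A set with index $j$ contributes at most two consecutive pairs, each with Gromov product at least $9\cdot2^jt$. Since $(x|y)_p=0$, inequality (\ref{visual}) gives
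$$1\leq4N\sum_{j\geq0}\exp(-9\varepsilon2^jt).$$
This is false for large $t$.
\end{proof}

The next lemma is the standard approximation of a quasitree by components of spheres.

\begin{Lem}\label{forest}
For all $N,r$ there is $D'$ such that for every $N$-doubling set $Q$ there are a forest $T$ and a simplicial surjection $\pi:P_r(Q)\to T$ for which the preimage of each vertex has diameter at most $D'$.

If $\eta$ chooses a preimage of each vertex of $T$, then there are linear maps $h:C_i(P_r(Q))\to C_{i+1}(P_{r+2D'}(Q))$ with
\begin{equation}\label{homotopy}
a=\eta\pi a+\partial ha+h\partial a ,
\end{equation}
such that $\supp ha$ lies in the $D'$-neighbourhood of $\supp a$.
\end{Lem}

\begin{proof}
Fix $o\in Y$ and call $\lfloor d(o,x)/r\rfloor$ the level of $x$. Identify two points of $Q$ of the same level $j$ if they are joined by an $r$-path in $Q$ all of whose points have level at least $j$. Let $T$ be the image of $P_r(Q)$ under this identification. The points of a simplex lie on at most two consecutive levels, so $T$ is a graph. Every vertex of $T$ has at most one neighbour of lower level and none of the same level, so $T$ is a forest.

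If $x$ and $y$ have level $j$ and are identified, then $d(o,[x,y])\geq jr-D$ by Lemma \ref{convex}. Hence $(x|y)_o\geq jr-D-\delta$ and $d(x,y)\leq D':=2(r+D+\delta)$. Finally $\eta\pi$ is contiguous to the inclusion $P_r(Q)\to P_{r+2D'}(Q)$, and $h$ is the usual prism operator.
\end{proof}

\begin{Lem}\label{passing}
Let $w\in[o,x_0]$ and $t=d(o,w)$. If $(x|x_0)_o\geq t$ and $(x'|x_0)_o<t-3\delta$, then there is $w'\in[x,x']$ with $d(w,w')\leq3\delta$, and $d(o,[x,w'])\geq t-4\delta$.
\end{Lem}

\begin{proof}
Since $(w|x_0)_o=t$, we have $(x|w)_o\geq t-\delta$ and $(x'|w)_o<t-2\delta$. Applying hyperbolicity to $x',x,w$ we get $(x|x')_o\leq(x'|w)_o+\delta$. Therefore
$$(x|x')_w=t+(x|x')_o-(x|w)_o-(x'|w)_o\leq2\delta .$$
This gives $w'$, and $(x|w')_o\geq(x|w)_o-3\delta\geq t-4\delta$.
\end{proof}

\subsection{Filling of Cycles}

Let $f:Y\to G$ be a quasiisometric embedding and let $B$ be a nilpotent resolution of length $n\geq1$ for $G$. Our aim is the following result.

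\begin{Pro}\label{filling}
For every $r$ there is $r'\geq r$ with the following property. For every $(n+1)$-chain $c$ in $P_r(Y)$ there is a chain $c'$ in $P_{r'}(Y)$ with $\partial c'=\partial c$, whose support lies in the $r'$-neighbourhood of $\supp\partial c$.
\end{Pro}

Fix $r$. The module $B_p$ has an $R$-basis consisting of cosets $e$. We write $|e|=p$ and $\partial e=\sum[e:e']\,e'$. The stabilizer of $e$ permutes the finitely many $e'$ with $[e:e']\neq0$, so a subgroup of finite index fixes each of them. There are finitely many orbits of basis elements. Hence there is $C_1$ such that $[e:e']\neq0$ implies that $e$, as a subset of $G$, lies in the $C_1$-neighbourhood of $e'$.

Since $B$ is exact, there is an equivariant chain map $g$ from the standard free resolution $R[G^{*+1}]$ to $B$ which preserves the augmentation. Choose a total order on $Y$, and for a simplex $y_0<\cdots<y_i$ of $P_r(Y)$ put
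$$\lambda(y_0,\ldots,y_i)=\sum_p g(f(y_0),\ldots,f(y_p))\otimes(y_p,\ldots,y_i).$$
This is the Alexander--Whitney map followed by a chain map, so it is a chain map. The augmentation of $B$ induces a left inverse of $\lambda$.

The tuples $(f(y_0),\ldots,f(y_p))$ have bounded diameter and so lie in finitely many $G$-orbits. Hence there is $C_2$ such that every coset occurring in $\lambda(y_0,\ldots,y_i)$ is within distance $C_2$ of all the points $f(y_j)$. Put
$$Y_e=\{y\in Y\mid d(f(y),e)\leq C_2+(n-|e|)C_1\}.$$
These sets have the following properties.
\begin{description}
\item[(i)] If $[e:e']\neq0$, then $Y_e\subset Y_{e'}$.
\item[(ii)] The number of $e$ for which $Y_e$ meets a ball is bounded in terms of the radius.
\item[(iii)] There is $N$ such that every $Y_e$ is $N$-doubling.
\end{description}
Property (iii) holds because word metrics on virtually nilpotent groups are doubling, the subgroups are undistorted, and $f$ is a quasiisometric embedding. By (i),
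$$\cT_t=\bigoplus_e\ e\otimes C_*(P_t(Y_e))$$
is a subcomplex of $B\otimes C_*(P_t(Y))$, and $\lambda$ takes values in $\cT_r$.

Now let $c$ be an $(n+1)$-chain in $P_r(Y)$ and let $z=\partial c$. Write $\lambda c=\sum e\otimes a_e$, so that $a_e$ has degree $n+1-|e|$. Comparing coefficients in $\partial\lambda c=\lambda z$, we see that the chains
\begin{equation}\label{relations}
\partial a_e\quad(|e|=n),\qquad\qquad\sum_e[e:e']\,a_e+(-1)^{n-1}\partial a_{e'}\quad(|e'|=n-1)
\end{equation}
are supported in $\supp z$. Let $D$ be the constant of Lemma \ref{convex} for $N$ and $r$, and put $r_1=r+2D+6\delta$. The following lemma is the main step.

\begin{Lem}\label{flux}
For every $r_0$ there is $\rho$, independent of $c$, such that the following holds. If $o\in Y$ satisfies $d(o,\supp z)>\rho$ and if $|e_0|=n$, then the $0$-chain $\partial a_{e_0}$ bounds in $P_{r_1}(Y_{e_0}\setminus B(o,r_0))$.
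\end{Lem}

\begin{proof}
We take $\rho$ large compared with $r_0$ and with all constants chosen so far. Gromov products are based at $o$. Split every chain as $a=a^{\inn}+a^{\out}$, where $a^{\inn}$ consists of the simplices contained in $B(o,\rho)$. An {\it exit point} of $Y_e$ is a point $x\in Y_e$ with $\rho-r<d(o,x)\leq\rho$. For $|e|=n$ put $\nu_e=\partial(a_e^{\inn})$. By (\ref{relations}) this $0$-chain is supported on exit points of $Y_e$. The chain $a_{e_0}^{\out}$ avoids $B(o,r_0)$, so it suffices to prove the assertion for $\nu_{e_0}$ in place of $\partial a_{e_0}$.

By (iii) the exit points of each $Y_e$ are covered by $N$ sets of diameter at most $\rho/20$. Two exit points in the same set have Gromov product greater than $\rho/2+2\delta$. Hyperbolicity now gives two facts.
\begin{description}
\item[(A)] Let $y\in Y$ be fixed. The numbers $(x|y)\leq\rho/2$, where $x$ is an exit point of $Y_e$, lie in $N$ intervals of length $\delta$.
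\item[(B)] The numbers $(x|y)\leq\rho/2$, where both $x$ and $y$ are exit points of $Y_e$, lie in $N^2$ intervals of length $2\delta$.
\end{description}
By (B) there is an interval $J_0=[t_0,t_1]\subset[\rho/4,\rho/2]$, of length at least a fixed positive multiple of $\rho$, which contains no Gromov product of two exit points of $Y_{e_0}$. Then $(x|y)>t_1$ is an equivalence relation on these points. Fix a class $\Omega$, a point $x_0\in\Omega$ and a unit speed geodesic $\gamma$ from $o$ to $x_0$.

\medskip
{\it Step 1: choice of a segment of $\gamma$.} Let $J=[u,v]\subset J_0$ have length greater than $r+3\delta$. Call a point $x$ {\it high} if $(x|x_0)>v$ and {\it low} if $(x|x_0)<u$. Let $\cE(J)$ be the set of all basis elements $e$ such that
$$d(\gamma(t),Y_e)\leq D+3\delta\qquad\text{for all }t\in(u+3\delta,v].$$
By Lemmas \ref{convex} and \ref{passing} we have:
\begin{description}
\item[(C)] If an $r$-path in $Y_e$ joins a high point to a low point, then $e\in\cE(J)$.
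\end{description}
By (ii) the cardinality of $\cE(J)$ is bounded by a constant $N_1$ which does not depend on $\rho$. Moreover $\cE(J)$ can only grow when $J$ shrinks.

Using (A), choose closed intervals $J_0\supset J_1\supset\cdots\supset J_{N_1+1}$ such that $J_{i+1}$ contains no number $(x|x_0)$ with $x$ an exit point of some $Y_e$, $e\in\cE(J_i)$. At each step we avoid at most $NN_1$ intervals of length $\delta$. So for large $\rho$ all these intervals can be taken longer than $r+3\delta$. For some $i\leq N_1$ we have $\cE(J_{i+1})=\cE(J_i)$. From now on let $J=J_{i+1}$ and $\cE=\cE(J)$. Then:
\begin{description}
\item[(D)] If $e\in\cE$, every exit point of $Y_e$ is high or low.
\end{description}

{\it Step 2: the coefficients of $\nu_{e_0}$ on $\Omega$ have sum zero.} For a $0$-chain $\nu$ let $\varphi(\nu)\in M$ be the sum of its coefficients at high points. On each connected component of $a_e^{\inn}$ the coefficients of $\nu_e$ have sum zero. So (C) implies:
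\begin{description}
\item[(E)] If $|e|=n$, $e\notin\cE$, and every exit point of $Y_e$ is high or low, then $\varphi(\nu_e)=0$.
\end{description}
We claim that
$$\Phi=\sum_{e\in\cE,\ |e|=n}e\otimes\varphi(\nu_e)\ \in\ B_n\otimes M$$
is a cycle. Let $|e'|=n-1$. If $e'\notin\cE$, then by (i) no $e\in\cE$ has $[e:e']\neq0$, and $e'$ does not occur in $\partial\Phi$.

Let $e'\in\cE$. By (i), (D) and (E) we have $\varphi(\nu_e)=0$ for all $e\notin\cE$ with $[e:e']\neq0$. Hence the coefficient of $e'$ in $\partial\Phi$ is $\varphi(\sum_e[e:e']\nu_e)$, where the sum runs over all $e$. Put $b=(\partial(a_{e'}^{\out}))^{\inn}$. By (\ref{relations}),
$$\sum_e[e:e']\,a_e^{\inn}=\pm\bigl(\partial(a_{e'}^{\inn})+b\bigr),\qquad\text{and so}\qquad\sum_e[e:e']\,\nu_e=\pm\partial b .$$
Every edge of $b$ lies in $B(o,\rho)$ and belongs to a triangle with a vertex outside this ball. So both its ends are exit points of $Y_{e'}$. Their Gromov products with $x_0$ differ by at most $r$. By (D) they are both high or both low. Thus $\varphi(\partial b)=0$, and the claim follows.

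The resolution $B$ splits over $R$, so $B_n\otimes M\to B_{n-1}\otimes M$ is injective. Therefore $\Phi=0$. The points of $\Omega$ are high and all other exit points of $Y_{e_0}$ are low. Hence the sum in question is $\varphi(\nu_{e_0})$. It vanishes because $\Phi=0$ if $e_0\in\cE$, and by (E) otherwise.

\medskip
{\it Step 3: closing up.} Call two points of $Y_{e_0}$ {\it linked} if they are joined by an $r_1$-path in $Y_{e_0}\setminus B(o,r_0)$. Consider the components of $a_{e_0}^{\inn}$ which contain a point of $\Omega\cap\supp\nu_{e_0}$.

Suppose first that all points of $\supp\nu_{e_0}$ in such a component lie in $\Omega$. Their coefficients have sum zero. A geodesic between two of them stays outside $B(o,t_1)$, and by Lemma \ref{convex} it stays within distance $D$ of $Y_{e_0}$. So these points are linked.

Now let $x\in\Omega$ lie in a component which also contains an exit point $x'\notin\Omega$. Apply Lemma \ref{passing} with $w=\gamma(t_1)$. Following $[x,w']$ and using Lemma \ref{convex}, we see that $x$ is linked to a point of $Y_{e_0}$ within distance $D+3\delta$ of $w$. Hence all points $x$ of this second kind are linked to each other. By Step 2 and the previous paragraph their coefficients have sum zero.

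Thus the part of $\nu_{e_0}$ in $\Omega$ bounds in $P_{r_1}(Y_{e_0}\setminus B(o,r_0))$. This holds for every class $\Omega$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{filling})]
Call a chain {\it near} if its support lies within a bounded distance of $\supp z$, with a bound independent of $c$. An element of $\cT_t$ is near if all its coefficient chains are. We show by descending induction on $p=n,\ldots,-1$ that for some $t$ independent of $c$ there are $u,u'\in\cT_t$ of degree $n+1$ such that
$$\partial(u+u')=\lambda z,\qquad u=\sum_{|e|\leq p}e\otimes u_e,\qquad u'\text{ is near.}$$
For $p=n$ take $t=r_1$, $u=\lambda c$ and $u'=0$.

Assume the statement for some $p\geq0$. Then $\partial u$ is near, and hence $\partial u_e$ is near for every $e$ with $|e|=p$. For each such $e$ apply Lemma \ref{forest} to $P_t(Y_e)$. We claim that $\eta\pi u_e$ is near.

If $p<n$, then $u_e$ has degree at least two, so $\pi u_e=0$. If $p=n$, then $u_e=a_e$. Let $\rho$ be given by Lemma \ref{flux} for $r_0=D'$, and let $o\in Y_e$ satisfy $d(o,\supp z)>\rho$. Then $\partial a_e=\partial a'$ for a chain $a'$ in $P_{r_1}(Y_e)$ which avoids all points with the same image as $o$. A $1$-chain in a forest is determined by its boundary. So $\pi a_e=\pi a'$ avoids the vertex $\pi(o)$. It follows that $\eta\pi a_e$ is supported within distance $\rho$ of $\supp z$, which proves the claim.

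By (\ref{homotopy}) the chain $u_e-\partial hu_e$ is near. Hence
$$u-(-1)^p\,\partial\sum_{|e|=p}e\otimes hu_e$$
is the sum of a near element of $\cT_{t+2D'}$ and an element involving only basis elements of degree less than $p$. It has the same boundary as $u$. This completes the induction.

For $p=-1$ we obtain a near element $u'$ with $\partial u'=\lambda z$. Its image under the augmentation of $B$ is the required chain $c'$.
\end{proof}

\subsection{Passage to the Boundary}

Fix $o\in Y$ and a visual metric on $\partial Y$. For each $\xi\in\partial Y$ choose a geodesic ray $\xi(\cdot)$ from $o$ to $\xi$. We use two standard properties.
\begin{description}
\item[(a)] There is a constant $r$ such that for every $k$, if $\xi$ and $\xi'$ are sufficiently close, then $d(\xi(j),\xi'(j))\leq r-1$ for all $j\leq k$.
\item[(b)] For all $r',\theta>0$ there is $k_0$ such that $d(\xi(j),\xi'(j'))\leq3r'$ with $j,j'\geq k_0$ implies $d(\xi,\xi')\leq\theta$.
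\end{description}

\begin{proof}[Proof (of Theorem \ref{upper})]
A resolution can be lengthened by zero modules. So it suffices to show that $\check H^n(\partial Y,A;R)=0$ for every closed set $A$. This group is the direct limit of the groups $H^n(P_t(\partial Y),P_t(A);R)$ for $t\to0$, see \cite[Chapter 6]{Sp}.

Assume that it contains a nonzero class, represented at scale $3\theta$. Let $A'$ be the closed $\theta$-neighbourhood of $A$. Pull the cocycle back by a map which sends each point of $A'$ to a nearest point of $A$ and fixes all other points. By contiguity we get a representative $\alpha$ on $P_\theta(\partial Y)$ which vanishes on $P_\theta(A')$.

Take $r$ from (a), then $r'$ from Proposition \ref{filling}, then an integer $k_0$ from (b), and an integer $k_1>k_0+3r'$. Choose $t\leq\theta/3$ so small that (a) applies for $k=k_1$ to points at distance at most $3t$.

There are a finite set $\Lambda\subset\partial Y$ and a map $(\partial Y,A)\to(\Lambda,\Lambda\cap A)$ which moves points by at most $t$. The composition $P_t(\partial Y)\to P_{3t}(\Lambda)\to P_\theta(\partial Y)$ is contiguous to the inclusion as a map of pairs. Hence $\alpha$ is not a coboundary on the finite pair $(P_{3t}(\Lambda),P_{3t}(\Lambda\cap A))$. Let $M$ be the module of relative $n$-cochains of this pair modulo coboundaries. Give each $n$-simplex not contained in $A$ the class of its dual cochain as coefficient. This defines a relative cycle $\zeta$ with coefficients in $M$, and $\alpha(\zeta)=[\alpha]\neq0$.

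Let $\zeta_j$ be the image of $\zeta$ under $\xi\mapsto\xi(j)$. The sum of the prisms between $\zeta_j$ and $\zeta_{j+1}$ for $k_0\leq j<k_1$ is an $(n+1)$-chain $c$ in $P_r(Y)$. Its boundary is $\zeta_{k_1}-\zeta_{k_0}$ plus a chain supported in
$$Y_A=\{\xi(j)\mid\xi\in A,\ k_0\leq j\leq k_1\}.$$
Let $c'$ be given by Proposition \ref{filling}. Let $c''$ consist of those simplices of $c'$ which have a vertex at distance at least $k_1-r'$ from $o$, and put $w=\partial c''-\zeta_{k_1}$.

Every vertex of $w$ has distance at least $k_1-2r'>k_0+r'$ from $o$. On the other hand $w=(\partial c-\zeta_{k_1})-\partial(c'-c'')$, and every vertex of $c'-c''$ is within distance $r'$ of $Y_A\cup\supp\zeta_{k_0}$. So all vertices of $w$ are within distance $r'$ of $Y_A$.

For each vertex $y$ of $c''$ or $\zeta_{k_1}$ choose $\xi_y\in\partial Y$ with $d(y,\xi_y(j))\leq r'$ for some $j\geq k_0$. By (b) the map $y\mapsto\xi_y$ sends $c''$ to a chain in $P_\theta(\partial Y)$ and $w$ to a chain in $P_\theta(A')$. Again by (b), its composition with $\xi\mapsto\xi(k_1)$ is contiguous on the simplices of $\zeta$ to the inclusion, as a map into the pair $(P_\theta(\partial Y),P_\theta(A'))$. Thus $\zeta$ is a boundary in this pair. This contradicts $\alpha(\zeta)\neq0$.
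\end{proof}

\begin{proof}[Proof (of Theorem \ref{main})]
Since $L$ is not a simplex, $n=\vcd W_L\geq1$. Theorem \ref{lower} for $R=\Z$ gives $q$ and the inequality $\rank_hG_L\geq n-1$. Let $Y$ be a proper geodesic hyperbolic space which embeds quasiisometrically into $G_L$. By Proposition \ref{resolution} and Theorem \ref{upper} we have $\dim_\Z\partial Y\leq n-1$. The space $Y$ has bounded growth at some scale, so $\partial Y$ is finite dimensional \cite[Theorem 9.2]{BoS}. By Alexandroff's theorem $\dim\partial Y=\dim_\Z\partial Y$.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{monotone})]
If $L'$ is a simplex, then $A_L$ has polynomial growth, so $L$ is a simplex as well. Otherwise put $n'=\vcd_RW_{L'}\geq1$. The group $A_{L'}\times\Z^m$ belongs to the join of $L'$ with a simplex, whose Coxeter group again has $\vcd_R=n'$. By Proposition \ref{resolution} and Theorem \ref{upper}, every hyperbolic group $\Gamma$ which embeds quasiisometrically into $A_L$ satisfies $\dim_R\partial\Gamma\leq n'-1$. Now apply Theorem \ref{lower}.
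\end{proof}

\begin{proof}[Proof (of Corollary \ref{plane})]
If $A_L$ is coherent, the $1$-skeleton of $L$ is chordal, and the components of every full subcomplex are contractible. Then $\vcd W_L\leq1$, and Proposition \ref{resolution} and Theorem \ref{upper} exclude $\Hy^2$. Otherwise $A_L$ retracts onto the group of a cycle of length at least four. For length four this is a product of two nonabelian free groups, which contains $\Hy^2$ by \cite{BDS}. For greater length it contains an undistorted closed hyperbolic surface group \cite{SDS,CW}.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{torsion})]
We have $H^2(L_p;\Z)=\Z/p$, and the second cohomology of every subcomplex is a quotient of this group. A shortest essential cycle in $L_p$ is a full subcomplex. So by (\ref{vcd}) the number $\vcd_RW_{L_p}$ equals $3$ for $R=\Z$ and for fields of characteristic $p$, and it equals $2$ for all other fields. Theorem \ref{main} gives the rank. Proposition \ref{resolution} and Theorem \ref{upper} over the rationals exclude $\Hy^3$. Corollary \ref{monotone} in characteristic $p$ excludes an embedding into $A(p')\times\R^m$.

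A product of right angled Artin groups belongs to the join of the complexes. The fifth cohomology of a join of two complexes of dimension at most two is the tensor product of their second cohomology groups. It is $\Z/p$ for $L_p*L_p$, and it vanishes for all full subcomplexes of $L_p*L_{p'}$. The latter complex contains the join of $L_p$ with a cycle as a full subcomplex, and this join has fourth cohomology $\Z/p$. Hence the two Coxeter groups have $\vcd$ equal to $6$ and $5$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
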